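\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\MString}{\mathrm{MString}}
\newcommand{\MO}[1]{MO\langle #1 \rangle}
\newcommand{\BO}[1]{BO\langle #1 \rangle}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\title{The Witten genus of highly connected manifolds}
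\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $k \ge 8$, the map $\pi_n\MO{k} \to \pi_n\tmf$ is
surjective for all sufficiently large $n$. Thus every topological modular form
of large degree is the Witten genus of a closed manifold of any preassigned
connectivity. We do this by showing that, once a $v_1$- or $v_2$-element is
inverted, $\pi_*\MO{k}$ becomes a $p$-adically dense subring of string bordism.
We also show that the degree at which surjectivity begins grows at least
quadratically with $k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Rokhlin's theorem says that the $\hat{A}$-genus of a closed spin $4$-manifold is
even. Atiyah, Bott, and Shapiro \cite{ABS} placed this in homotopy theory by
refining the $\hat{A}$-genus to a map
$$ \MSpin \to \ko. $$
This map is surjective on homotopy groups, so real $K$-theory accounts for every
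constraint on the $\hat{A}$-genus of a spin manifold.

The next stage of the Whitehead tower of $BO$ brings new constraints. The Witten
genus of a closed string $n$-manifold is an integral modular form of weight
$n/2$, and Ando, Hopkins, and Rezk \cite{AHR} refined it to a map of
$E_\infty$-rings
$$ \MString \to \tmf $$
to connective topological modular forms. The modular forms which come from
$\pi_*\tmf$ are the integral combinations of the monomials
\begin{equation}\label{eq:lattice}
a_{i,j,r}\, c_4^i c_6^j \Delta^r, \qquad
a_{i,j,r} =
\begin{cases}
24/\gcd(24,r), & i = j = 0, \\
2, & j = 1, \\
1, & \text{otherwise},
\end{cases}
\end{equation}
where $i,r \ge 0$ and $j \in \{0,1\}$ \cite{Hopkins}, \cite{BR}. Devalapurkar
\cite{Dev}, establishing a claim of Hopkins and Mahowald, proved that
$\pi_*\MString \to \pi_*\tmf$ is surjective. Once again the list of constraints
is complete.

The Whitehead tower does not stop here. Let $\MO{k}$ be the Thom spectrum of the
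$(k-1)$-connected cover of $BO$, so that $\MO{8} = \MString$. In dimensions
$n \ge 2k$, every element of $\pi_n\MO{k}$ is represented by a closed
$(k-1)$-connected manifold.

\begin{question}\label{ques:main}
For $k > 8$, what is the image of $\pi_n\MO{k} \to \pi_n\tmf$? In particular, does
higher connectivity force further congruences on the Witten genus in
arbitrarily large dimensions?
\end{question}

If $n$ is fixed, the image shrinks as $k$ grows. For $k > n > 0$ it is the
Hurewicz image, which is a finite group. Our main theorem says that the opposite
happens if $k$ is fixed.

\begin{thm}\label{thm:main}
For every $k \ge 8$ there is an integer $N$ such that
$$ \pi_n\MO{k} \to \pi_n\tmf $$
is surjective for all $n \ge N$.
\end{thm}

No primes are inverted in this statement, and it includes the torsion of
$\pi_*\tmf$. It has the following geometric consequences.

\begin{cor}\label{cor:geometric}
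Fix $k \ge 7$. For all sufficiently large $n$, the following hold.
\begin{enumerate}
\item Every element of $\pi_n\tmf$ is represented by a closed $k$-connected
$n$-manifold.
\item The Witten genera of closed $k$-connected $n$-manifolds are exactly the
integral combinations of the forms (\ref{eq:lattice}) of weight $n/2$.
\item If $8 \mid n$, there is a closed $k$-connected $n$-manifold with
$\hat{A}$-genus $1$.
\end{enumerate}
\end{cor}

\begin{rmk}
Part (1) applies to torsion classes which no framed manifold represents. By
\cite[Thm.~1.2]{BMQ}, the nonzero $2$-primary classes of $\pi_{24r+3}\tmf$ with
$r > 0$ are of this kind.
\end{rmk}

Let $N(k)$ be the least nonnegative integer $N$ for which
Theorem~\ref{thm:main} holds. Our proof gives no upper bound for $N(k)$. We do
prove that it is much larger than the dimension $2k$ at which
$(k-1)$-connected manifolds other than homotopy spheres can first occur.

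\begin{thm}\label{thm:lower}
Let $p \ge 5$ be prime, and let $M$ be a closed $(4p-1)$-connected manifold of
dimension $0 < n < 2p^2-2$. Then the Witten genus of $M$ vanishes at every
supersingular elliptic curve in characteristic $p$. Consequently
$$ N(k) \ge \left(\tfrac{1}{8} - o(1)\right) k^2. $$
\end{thm}

To our knowledge, the conclusion of Theorem~\ref{thm:main} was previously known
only for $k = 8$. The closest earlier work for larger $k$ is that of Hovey
\cite{Hovey}. He introduced $v_n$-elements in ring spectra, studied them in
$\MO{k}$, and obtained highly connected manifolds of $\hat{A}$-genus $1$ in
suitable dimensions. In low dimensions, Burklund and Senger \cite{BS} used
(\ref{eq:lattice}) to study $11$-connected $24$-manifolds, and Abdallah
\cite{Abdallah} has made calculations with $\MO{9}$.

We will deduce Theorem~\ref{thm:main} from Devalapurkar's theorem by comparing
$\MO{k}$ with $\MString$, one prime at a time. The comparison works at every
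chromatic height. Write $I_n = (p,v_1,\ldots,v_{n-1}) \subset BP_*$.

\begin{thm}\label{thm:dense}
Let $h \ge 1$ and $k \ge l \ge 2h+2$. Let $f \in \pi_*\MO{k}_{(p)}$ be an element of
even degree whose Hurewicz image lies in $I_{h+1} \cdot BP_*\MO{k}$. Then
$$ \pi_*\MO{k}_{(p)}[f^{-1}] \to \pi_*\MO{l}_{(p)}[f^{-1}] $$
is injective, and its cokernel is a $\QQ$-vector space.
\end{thm}

That the cofiber of this map of spectra is rational follows quickly from a
theorem of Carmeli, Schlank, and Yanovski \cite{CSY}. This lets us lift classes
modulo powers of $p$, but it does not produce closed manifolds, because the
Bocksteins of the lifts could be nonzero and infinitely divisible. The main
point of Theorem~\ref{thm:dense} is that this does not happen. We prove it
using a divisibility property of the logarithm of a formal group.

There are enough elements $f$ to control any target of finite height, and this
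gives the following.

\begin{thm}\label{thm:fp}
Let $h \ge 1$ and $k \ge l \ge 2h+2$. Let $R$ be a connective
$\MO{l}_{(p)}$-module whose homotopy groups are finitely generated over
$\ZZ_{(p)}$. Suppose that $\bigoplus_n \pi_n(R \wedge W)$ is finite for some finite
spectrum $W$ of type $h+1$. Then, for any module map $\MO{l}_{(p)} \to R$, the groups
$\pi_n\MO{k}_{(p)}$ and $\pi_n\MO{l}_{(p)}$ have the same image in $\pi_nR$ for all
sufficiently large $n$.
\end{thm}

The case $h = 2$, $l = 8$, $R = \tmf_{(p)}$ is Theorem~\ref{thm:main} at the
prime $p$. A short argument then makes the bound on $n$ independent of $p$.

The injectivity in Theorem~\ref{thm:dense} also has a consequence for framed
manifolds. Let $V$ be a finite $p$-local spectrum of type $2$ with a $v_2$-self
map $v$. A map from a sphere to $V$ and a map from $V$ to a sphere, composed with
the iterates $v^s$, define a \emph{$v_2$-periodic family} $x_s \in \pi_*S_{(p)}$.

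\begin{cor}\label{cor:families}
If $x_s$ maps to zero in $\pi_*\MString_{(p)}$ for all large $s$, then, for each
$k$, it maps to zero in $\pi_*\MO{k}_{(p)}$ for all large $s$.
\end{cor}

\subsection*{Conventions}

\begin{itemize}
\item Manifolds are smooth. Modules over $E_\infty$-rings are highly structured.
\item In Sections~\ref{sec:vn} and~\ref{sec:dense}, and in Section~\ref{sec:lift}
until we say otherwise, all spectra are localized at a fixed prime $p$.
Cohomology has $\FF_p$ coefficients unless others are shown.
\item A spectrum is \emph{even} if it is connective and its homology with
$\ZZ_{(p)}$ coefficients is free, of finite type, and concentrated in even
degrees.
\item $\Ext^s(M)$ means $\Ext^{s,*}_{BP_*BP}(BP_*,M)$. The $v_n$ are Hazewinkel's
generators, $K(0) = H\QQ$, and $K(\infty) = H\FF_p$.
\end{itemize}

\subsection*{Outline of paper}

Section~\ref{sec:prelim} states the results we quote. In Section~\ref{sec:vn} we
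construct $v_n$-elements in $\pi_*\MO{k}$ and bound the exponent of the kernel of
the $BP$-Hurewicz map. Section~\ref{sec:dense} proves Theorem~\ref{thm:dense}. In
Section~\ref{sec:lift} we deduce Theorems~\ref{thm:fp} and~\ref{thm:main} and the
two corollaries. Section~\ref{sec:lower}, which is independent of
Sections~\ref{sec:vn}--\ref{sec:lift}, proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Highly connected bordism}

The maps $\BO{j+1} \to \BO{j}$ are infinite loop maps with fiber $K(\pi_jBO,j-1)$.
They induce $E_\infty$-maps $\MO{j+1} \to \MO{j}$. A closed $(k-1)$-connected
manifold has a $\BO{k}$-structure. Conversely, if $n \ge 2k$, surgery below the
middle dimension replaces any closed $n$-dimensional $\BO{k}$-manifold by a
bordant one which is $(k-1)$-connected \cite{Kreck}.

\subsection*{Nilpotence and finite localization}

We use two theorems of Hopkins and Smith \cite{HS}. The \emph{nilpotence theorem}
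says that an element in the homotopy of a $p$-local ring spectrum $E$ is
nilpotent if its image in $K(m)_*E$ is nilpotent for all $0 \le m \le \infty$. The
\emph{thick subcategory theorem} says that a thick subcategory of finite
$p$-local spectra which contains a spectrum of type $m$ contains every spectrum
of type at least $m$.

For each $h$ there is a cofiber sequence
\begin{equation}\label{eq:Lf}
\varinjlim_\alpha W_\alpha \to S_{(p)} \to L_h^fS,
\end{equation}
where the colimit is filtered, the $W_\alpha$ are finite of type at least $h+1$,
and $L_h^fS$ is a ring spectrum which is $K(m)$-acyclic for $h < m \le \infty$
\cite{Miller}.

\begin{thm}[{\cite[Thm.~E]{CSY}}]\label{thm:CSY}
Let $E$ be a $p$-local ring spectrum with $K(m)_*E = 0$ for all $m > h$. Then
$E \wedge \Sigma^\infty K = 0$ for every $h$-connected $\pi$-finite pointed space $K$.
\end{thm}

\subsection*{Modules over the reduced powers}

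Let $P = H^*BP$ be the quotient of the Steenrod algebra by the two-sided ideal
generated by the Bockstein. It acts on the cohomology of every even spectrum.
Its dual is $\FF_p[\xi_1,\xi_2,\ldots]$, with $|\xi_t| = 2(p^t-1)$, and the coaction
on the generator of $H^2(\CP^\infty)$ is $x \mapsto \sum_i x^{p^i} \otimes \xi_i$. At
$p = 2$, the algebra $P$ is the Steenrod algebra with its degrees doubled.

Let $E_t \subset P$ be the sub-Hopf algebra dual to $\FF_p[\xi_t]/(\xi_t^{p^t})$. It
is a truncated polynomial algebra of height $p$ on the Milnor elements $P^s_t$
with $s < t$, and its primitives are spanned by $P^0_t$. A bounded below
$P$-module is free if its Margolis homology with respect to each $P^s_t$,
$s<t$, vanishes \cite{AM}, \cite{MP}, \cite{MW}. We use this in the following form.

\begin{thm}\label{thm:free}
A bounded below $P$-module which is free over $E_t$ for every $t \ge 1$ is free
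over $P$.
\end{thm}

\subsection*{Topological modular forms}

Besides the results of \cite{AHR} and \cite{Dev} stated in
Section~\ref{sec:intro}, we need three standard facts. The groups $\pi_n\tmf$ are
finitely generated. There is an isomorphism
$\pi_*\tmf[1/6] \cong \ZZ[1/6][c_4,c_6]$. Finally, $\tmf_{(p)}$ has fp-type $2$ in the
sense of \cite{MR}: the total homotopy of $\tmf \wedge W$ is finite when $W$ has
type $3$.

The last fact holds because the smash product of $\tmf_{(p)}$ with a suitable
finite spectrum of type $0$ is a complex oriented ring spectrum with homotopy
$\ZZ_{(2)}[a_1,a_3]$, $\ZZ_{(3)}[a_2,a_4]$, or $\ZZ_{(p)}[c_4,c_6]$ \cite{Mathew}. In each
of these rings $p,v_1,v_2$ is a regular sequence.

\section{\texorpdfstring{$v_n$}{vn}-elements in \texorpdfstring{$\MO{k}$}{MO<k>}}
\label{sec:vn}

Fix $k \ge 4$ and write $A = \MO{k}$. The methods of this section are not new.
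The use of $v_n$-elements in $A$ goes back to \cite{Hovey}. Smashing a Thom
spectrum with a finite complex to obtain a wedge of copies of $BP$ is the
technique of \cite{HR}, and the finite complex is due to J.~Smith
\cite[App.~C]{Orange}. We give full proofs of the statements we need.

\subsection*{An even Thom spectrum}

The homology of $A$ has torsion, so we work with an even ring which maps to it.
Let $Z = \Omega^\infty\Sigma^{2k}MU$. By a theorem of Wilson \cite{Wilson}, the
integral homology of $Z$ is free, of finite type, and concentrated in even
degrees. The orientation $MU \to \ku$ and the Bott map give an infinite loop map
$$ \gamma: Z \to BU. $$
Its realification lifts to an infinite loop map $Z \to \BO{k}$, since $Z$ is
$(2k-1)$-connected. The Thom spectrum $T$ of $\gamma$ is therefore an even
$E_\infty$-ring with an $E_\infty$-map $T \to A$.

\begin{lem}\label{lem:T}
$H^*T$ is free over $E_t$ for $t \ge k$.
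\end{lem}

\begin{proof}
Let $U$ be the Thom class and put $q = p^t-1$. Then $P^0_tU = s_q(\gamma)U$, where
$s_q$ is the $q$th power sum of the Chern roots. The product of the $MU$-Euler
classes defines a map $(\CP^\infty)^k \to Z$. It pulls $\gamma$ back to
$\pm\prod_i(L_i-1)$, where $L_i$ is a line bundle whose first Chern class $x_i$
generates the cohomology of the $i$th factor. Hence $s_q(\gamma)$ pulls back to
$$ \pm \sum_{\substack{a_1+\cdots+a_k = q \\ a_i \ge 1}}
\binom{q}{a_1,\ldots,a_k} x_1^{a_1}\cdots x_k^{a_k}. $$
Take $a_i = (p-1)p^{i-1}$ for $i<k$ and $a_k = p^t-p^{k-1}$. These add without
carries in base $p$, so their multinomial coefficient is nonzero mod $p$. Thus
$P^0_tU \ne 0$.

The coalgebra map $E_t \to H^*T$, $\theta \mapsto \theta U$, is injective on primitives,
and so it is injective. The lemma follows from the theorem of Milnor and Moore
on connected module coalgebras \cite[Thm.~4.4]{MM}.
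\end{proof}

\subsection*{A finite complex}

\begin{lem}[Smith]\label{lem:X}
There is a nonzero finite even spectrum $X$ such that $H^*X$ is free over $E_t$ for
all $t < k$.
\end{lem}

\begin{proof}
Let $d = p^{2k}$, and let $\lambda$ be the partition with $d$ rows of lengths
$$ (p-1)d,\ (p-1)(d-1),\ \ldots,\ p-1. $$
Let $m$ be its size. Each hook length of $\lambda$ has the form $pa+b$ with
$1 \le b \le p-1$. A unit multiple of the Young symmetrizer of $\lambda$ is therefore
an idempotent $e \in \ZZ_{(p)}[\Sigma_m]$. Let $X$ be the summand of
$(\Sigma^\infty\CP^d)^{\wedge m}$ which it defines. Then $X$ is finite and even. It is
nonzero because $\widetilde{H}^*(\CP^d;\QQ)$ has dimension $d$ and $\lambda$ has $d$
rows.

Put $H = \widetilde{H}^*(\CP^d)$ and fix $t<k$. With $q = p^t-1$, the coaction of the
dual of $E_t$ sends $x^q$ to $x^q(1+x^q\xi_t)^q$. All the coefficients
$\binom{q}{i}$, $0 \le i \le q$, are nonzero mod $p$, and $q(q+1) \le d$. So $x^q$
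generates a free $E_t$-submodule of $H$. As $E_t$ is self-injective, this
submodule has a complement $H'$, and $\dim H' < d$.

We obtain a $\Sigma_m$-equivariant splitting of $E_t$-modules
$H^{\otimes m} = (H')^{\otimes m} \oplus F$ with $F$ free. Antisymmetrization over the
first column of $\lambda$, which has length $d$, annihilates $(H')^{\otimes m}$. Hence
so does $e$. Thus $H^*X$ is a summand of $F$, and is free.
\end{proof}

Let $\rho$ denote the rank of the homology of $X$.

\begin{cor}\label{cor:wedge}
$T \wedge X$ is a wedge of suspensions of $BP$.
\end{cor}

\begin{proof}
The tensor product of a free $E_t$-module with any $E_t$-module is free. So
$H^*(T \wedge X)$ is free over $P$, by Lemmas~\ref{lem:T} and~\ref{lem:X} and
Theorem~\ref{thm:free}. Since $T \wedge X$ is even, each element of a $P$-basis lifts
to $BP^*(T \wedge X)$. The lifts give a map to a finite type wedge of suspensions of
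$BP$. It is an isomorphism on cohomology, and hence an equivalence.
\end{proof}

\subsection*{Descent from \texorpdfstring{$BP$}{BP}}

Let $\epsilon: J \to S$ be the fiber of the unit $S \to BP$.

\begin{prop}\label{prop:descent}
\leavevmode
\begin{enumerate}
\item For every $T$-module $N$, the kernel of $\pi_*N \to BP_*N$ is annihilated by
$\rho$.
\item $\Ext^s(BP_*T)$ is annihilated by $\rho$ for $s>0$.
\item The map $\epsilon^{\wedge s} \wedge T: J^{\wedge s} \wedge T \to T$ is null for
some $s$.
\end{enumerate}
\end{prop}

\begin{proof}
The composite $S \to X \wedge DX \to S$ of the coevaluation and the evaluation has
degree $\rho$. So multiplication by $\rho$ on $T$ factors through
$T \wedge X \wedge DX$, which is a wedge of suspensions of $BP$ by
Corollary~\ref{cor:wedge}. This proves (2).

The smash product of $\epsilon$ with a wedge of suspensions of $BP$ is null, so the
same factorization shows that $\rho(\epsilon \wedge T) = 0$. A $T$-module $N$ is a
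retract of $T \wedge N$, so $\rho(\epsilon \wedge N) = 0$. The kernel in (1) is the
image of $\epsilon \wedge N$ on homotopy groups, and (1) follows.

The finite spectra $Y$ such that $\epsilon^{\wedge s} \wedge T \wedge Y$ is null for
some $s$ form a thick subcategory. It contains $X$, which has type $0$, and so it
contains $S$. This is (3).
\end{proof}

\begin{prop}\label{prop:vn}
For each $n \ge 1$ there is an element $f_n \in \pi_*A$ whose Hurewicz image is
congruent to a positive power of $v_n$ modulo $I_n \cdot BP_*A$.
\end{prop}

\begin{proof}
It is enough to find such an element in $\pi_*T$. The comodule algebra
$M = BP_*T$ is commutative, evenly graded, and free over $BP_*$. Consider
$$ \mathcal{E} = BP_*(T \wedge X \wedge DX) = \End_M(M \otimes_{BP_*} BP_*X), $$
a ring of $\rho \times \rho$ matrices over $M$. As a comodule it is a sum of
suspensions of $BP_*BP$. Hence $\Ext^1(\mathcal{E} \otimes_{BP_*} I_n) = 0$, and the
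primitive $v_n \cdot \mathrm{id}$ of $\mathcal{E}/I_n\mathcal{E}$ lifts to a primitive
$a \in \mathcal{E}$.

The primitive $a$ is a comodule endomorphism of $M \otimes_{BP_*} BP_*X$. Passing to
the top exterior power over $M$ shows that $y = \det a \in M$ is primitive. By
construction,
$$ y \equiv v_n^\rho \pmod{I_nM}. $$

Regard $y$ as a class on the zero line of the Adams--Novikov spectral sequence of
$T$. This is a spectral sequence of graded commutative algebras
\cite[Ch.~2]{Green}. If a class $w$ on the zero line survives to $E_r$, then
$$ d_r(w^\rho) = \rho\, w^{\rho-1}d_r(w) = 0 $$
by Proposition~\ref{prop:descent}(2). Therefore some power $y^e$ survives to
$E_{s+1}$, where $s$ is as in Proposition~\ref{prop:descent}(3). This means that the
boundary of $y^e$ in $\pi_*(J \wedge T)$ lifts to $\pi_*(J^{\wedge (s+1)} \wedge T)$. The
map $J^{\wedge(s+1)} \wedge T \to J \wedge T$ is null, so this boundary is zero, and
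$y^e$ comes from $\pi_*T$.
\end{proof}

The element $f_n$ has positive even degree. It acts on $K(n)_*A$ as a power of
$v_n$, and it acts as zero on $K(m)_*A$ for $n < m \le \infty$.

\section{The localized Whitehead tower}\label{sec:dense}

In this section we prove Theorem~\ref{thm:dense}. Fix $h$, $k$, $l$, and $f$ as in
its statement. For $l \le j \le k$, define the $A$-module
$$ A_j = \MO{j}[f^{-1}]. $$
For $l \le j<k$, let $C_j$ be the cofiber of $A_{j+1} \to A_j$. We will show that
$C_j$ is rational, and that $A_j \to C_j$ is surjective, first on $BP$-homology and
then on homotopy.

\subsection*{The cofibers}

\begin{lem}\label{lem:rational}
The spectrum $C_j$ is rational.
\end{lem}

\begin{proof}
The element $f$ acts as zero on $K(m)_*A$ for $h<m \le \infty$, so
Theorem~\ref{thm:CSY} applies to the ring spectrum $A_k = A[f^{-1}]$. Let
$F = K(\pi_jBO,j-1)$. We claim that
\begin{equation}\label{eq:acyclic}
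A_k \wedge \Sigma^\infty F \wedge S/p = 0.
\end{equation}
If $\pi_jBO$ is finite, then $F$ is $\pi$-finite and $h$-connected, and the claim is
immediate. If $\pi_jBO = \ZZ$, the map
$$ \varinjlim_r K(\ZZ/p^r,j-2) \to K(\ZZ,j-1) $$
is a mod $p$ homology equivalence. The spaces on the left are $\pi$-finite and
$(j-3)$-connected, and $j-3 \ge h$. This proves the claim.

The Thom spectrum $\MO{j}$ is the colimit of a family of spheres over $\BO{j}$. The
spectrum $\MO{j+1}$ is the colimit of the family obtained by smashing each of these
spheres with the corresponding fiber $F_+$. The cofiber $C$ of
$\MO{j+1} \to \MO{j}$ is thus a colimit of spectra equivalent to
$\Sigma\Sigma^\infty F$. By (\ref{eq:acyclic}), $A_k \wedge C \wedge S/p = 0$. Computing
$C_j = A_k \wedge_A C$ by the bar construction, we find that $C_j \wedge S/p = 0$.
\end{proof}

\subsection*{The coefficients of the logarithm}

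Write $\log x = \sum_{n \ge 0} \ell_nx^{p^n}$ for the logarithm of the formal group
law of $BP$. Then $\ell_0 = 1$ and
\begin{equation}\label{eq:haz}
p\ell_n = \sum_{0 \le i<n} \ell_i v_{n-i}^{p^i} \qquad (n \ge 1).
\end{equation}
Let $L \subset BP_* \otimes \QQ$ be the $BP_*$-submodule generated by the $\ell_n$.

\begin{lem}\label{lem:log}
Let $\Gamma$ be a commutative $BP_*$-algebra with $I_{h+1}\Gamma = \Gamma$. Then
multiplication by $p$ is surjective on $L^{\otimes h} \otimes \Gamma$, where the
tensor products are taken over $BP_*$.
\end{lem}

\begin{proof}
Fix $r \ge 1$. Equation (\ref{eq:haz}) with $n = i+r$ shows that
$v_r^{p^i}\ell_i$ is congruent modulo $I_rL$ to a combination of
$\ell_0,\ldots,\ell_{i-1}$. By induction on $i$, every element of $L/I_rL$ is killed
by a power of $v_r$. The same is then true of the $\Gamma$-module
$$ N_r = (L/I_rL) \otimes \Gamma. $$
Since $v_h$ is a unit in $\Gamma/I_h\Gamma$, we have $N_h = 0$.

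Now take tensor powers over $\Gamma$, and suppose that $N_{r+1}^{\otimes s} = 0$. Then
$N_r^{\otimes s}/v_r = N_{r+1}^{\otimes s} = 0$, so $N_r^{\otimes s}$ is
$v_r$-divisible. Its tensor product with the $v_r$-power torsion module $N_r$
vanishes, that is, $N_r^{\otimes(s+1)} = 0$. Descending from $r = h$ gives
$N_1^{\otimes h} = 0$, which is the assertion.
\end{proof}

\subsection*{Surjectivity on \texorpdfstring{$BP$}{BP}-homology}

If $4 \nmid j$, then $A_{j+1} \to A_j$ is a rational equivalence, and $C_j = 0$ by
Lemma~\ref{lem:rational}. So in this subsection we assume that $j = 2m$ is
divisible by $4$. Note that $m-1 \ge h$.

The Pontryagin ring of $\BO{j}$ is
$$ H_*(\BO{j};\QQ) = H_*(\BO{j+1};\QQ)[y], $$
where $y$ is a spherical class of degree $j$. Let $\iota \in H^j(\BO{j};\QQ)$ be dual
to $y$. The class $\iota$ is primitive, so cap product with $\iota$ is a derivation.
Evaluating it on the spherical generators shows that it is $\partial/\partial y$.

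Set
$$ B = BP_*A_j \otimes \QQ, \qquad B_0 = BP_*A_{j+1} \otimes \QQ. $$
The Thom isomorphism in rational homology is multiplicative, and $f$ comes from
$\MO{j+1}$. Hence $B = B_0[y]$, and cap product with $\iota$ extends to the locally
nilpotent derivation $\partial = \partial/\partial y$ of $B$, with kernel $B_0$. Let
$B' \subset B$ be the image of $BP_*A_j$. It is a subring with $B' \otimes \QQ = B$.

\begin{lem}\label{lem:slice}
For every $a \ge 0$ there is an element $z \in B'$ with $\partial z = p^{-a}$.
\end{lem}

\begin{proof}
Let $Y = S^2 \wedge (\CP^\infty)^{\wedge(m-1)}$, and let $\xi \in \widetilde{K}(Y)$ be the
external product of the reduced Hopf bundles. Since $Y$ is $(j-1)$-connected, the
realification of $\xi$ lifts to a map $Y \to \BO{j}$. On the bottom cell $S^j$ this
is a nonzero element of $\pi_jBO = \ZZ$. So $\iota$ pulls back to
$$ c\, u\, x_1 \cdots x_{m-1}, \qquad c \in \QQ^\times, $$
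where $u$ and the $x_i$ are the two-dimensional generators for the factors of $Y$.

Let $z \in BP_*(Y^\xi)$, and use the same letter for its image in $B'$ under the map
of Thom spectra $Y^\xi \to \MO{j}$. Since $Y$ is a suspension, products of reduced
cohomology classes of $Y$ vanish. Cap product with $\iota$ therefore takes values in
$H_0(Y;\QQ)$, and
$$ \partial z = \langle \iota U_H, z \rangle \in BP_* \otimes \QQ, $$
where $U_H$ is the Thom class in rational cohomology.

The bundle $\xi$ is complex, so it also has a Thom class $U_{BP}$. Rationally
$U_{BP} = (1+w)U_H$ with $w$ a reduced class, and so $\iota U_H = \iota U_{BP}$. Moreover
$x_i = \log x_i^{BP}$, where $x_i^{BP}$ is the $BP$-Euler class. Under the Thom
isomorphism $BP_*(Y^\xi) \cong BP_*(Y)$, take $z$ to be the basis element dual to
$u\prod_i (x_i^{BP})^{p^{n_i}}$. Then
$$ \partial z = c\, \ell_{n_1} \cdots \ell_{n_{m-1}}. $$
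As $\ell_0 = 1$ and $m-1 \ge h$, we conclude that $\partial B'$ contains $c$ times every
product of $h$ of the $\ell_n$.

Let $\Gamma \subset B'$ be the image of $BP_*A_k$. It lies in $B_0$, so $\partial B'$ is a
$\Gamma$-module. Thus $\partial B'$ contains $cL^h\Gamma$, where $L^h\Gamma$ is the image of
$L^{\otimes h} \otimes \Gamma$ in $B$. The element $f$ is a unit of $\Gamma$ which lies in
$I_{h+1}\Gamma$. By Lemma~\ref{lem:log}, $L^h\Gamma$ is a $p$-divisible
$\ZZ_{(p)}$-submodule of $B$. It contains $1$, and hence it contains $\QQ$.
\end{proof}

\begin{prop}\label{prop:BPonto}
The map $BP_*A_j \to BP_*C_j$ is surjective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:rational}, $BP_*C_j = B/B_0$, and $\partial$ identifies this quotient
with $B$. So we must show that $\partial B' = B$.

Let $w \in B$. Only finitely many of the elements $\partial^iw$ are nonzero. Choose $a$
so large that
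$$ \frac{p^a\,\partial^iw}{(i+1)!} \in B' \quad \text{for all } i \ge 0, $$
and choose $z \in B'$ with $\partial z = p^{-a}$ by Lemma~\ref{lem:slice}. The finite sum
$$ \widetilde{w} = \sum_{i \ge 0} (-1)^i\, \frac{(p^az)^{i+1}}{(i+1)!}\, \partial^iw $$
then lies in $B'$. Since $\partial(p^az) = 1$, the sum for $\partial\widetilde{w}$ telescopes
to $w$.
\end{proof}

\subsection*{Surjectivity on homotopy}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
For $l \le j<k$, let $K$ be the image of the boundary map
$\pi_{*+1}C_j \to \pi_*A_{j+1}$. By Lemma~\ref{lem:rational}, $K$ is a divisible group.

The boundary map is zero on $BP$-homology. This is
Proposition~\ref{prop:BPonto} if $4 \mid j$, and otherwise $C_j = 0$. So $K$ lies in
the kernel of the $BP$-Hurewicz map of $A_{j+1}$. Since $A_{j+1}$ is a $T$-module,
Proposition~\ref{prop:descent}(1) gives $\rho K = 0$. A divisible group of finite
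exponent is zero. We therefore have short exact sequences
$$ 0 \to \pi_*A_{j+1} \to \pi_*A_j \to \pi_*C_j \to 0. $$
It follows that $\pi_*A_k \to \pi_*A_l$ is injective, and that its cokernel is an
iterated extension of $\QQ$-vector spaces.
\end{proof}

\section{Lifting elements of \texorpdfstring{$\pi_*\tmf$}{pi tmf} to
\texorpdfstring{$\pi_*\MO{k}$}{pi MO<k>}}\label{sec:lift}

\subsection*{Finite generation}

Let $h$, $k$, $l$, and $R$ be as in Theorem~\ref{thm:fp}. Choose
$f_1,\ldots,f_h \in \pi_*A$ by Proposition~\ref{prop:vn}. The graded polynomial ring
$$ \Lambda = \ZZ_{(p)}[f_1,\ldots,f_h] $$
acts on the homotopy of every $A$-module. For an $A$-module $N$, we write
$N/(p,f_1,\ldots,f_i)$ for the iterated cofiber.

\begin{lem}\label{lem:finite}
The total homotopy of $R/(p,f_1,\ldots,f_h)$ is finite.
\end{lem}

\begin{proof}
The compact $A$-module $K = A/(p,f_1,\ldots,f_h)$ is $K(m)$-acyclic for
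$0 \le m \le h$, because $p$ acts invertibly on $K(0)_*A$ and $f_m$ acts invertibly on
$K(m)_*A$. The endomorphism spectrum $\End_A(K)$ is built from finitely many
suspensions of $K$, so it is also $K(m)$-acyclic for $m \le h$. Thus the ring
spectrum $L_h^fS \wedge \End_A(K)$ is $K(m)$-acyclic for all $0 \le m \le \infty$, and it
is zero by the nilpotence theorem. Its module $L_h^fS \wedge K$ is then zero as
well.

By (\ref{eq:Lf}), $K \simeq \varinjlim K \wedge W_\alpha$. By compactness, $K$ is a retract
of some $K \wedge W_\alpha$ as an $A$-module. So $R \wedge_A K$ is a retract of
$(R \wedge W_\alpha)/(p,f_1,\ldots,f_h)$. The total homotopy of $R \wedge W_\alpha$ is finite,
by the hypothesis on $R$ and the thick subcategory theorem. The lemma follows.
\end{proof}

\begin{cor}\label{cor:fg}
$\pi_*R$ is a finitely generated $\Lambda$-module.
\end{cor}

\begin{proof}
Let $N$ be a connective $A$-module such that $\pi_*(N/f_i)$ is finitely generated
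over $\Lambda$. Since $\Lambda$ is Noetherian, the submodule $(\pi_*N)/f_i$ is finitely
generated. Since $f_i$ has positive degree, so is $\pi_*N$. Starting from
Lemma~\ref{lem:finite} and applying this $h$ times, we see that $\pi_*(R/p)$ is
finitely generated. Hence so is its submodule $(\pi_*R)/p$. Lifts of its generators
generate $\pi_*R$, by Nakayama's lemma in each degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Let $Q$ be the image of $\pi_*\MO{l}$ in $\pi_*R$, modulo the image of $\pi_*A$. It is a
finitely generated $\Lambda$-module by Corollary~\ref{cor:fg}.

For $1 \le i \le h$, the Hurewicz image of $f_i$ lies in $I_{h+1} \cdot BP_*A$. So
Theorem~\ref{thm:dense} shows that $Q[f_i^{-1}]$ is a quotient of a $\QQ$-vector
space, and therefore $(Q/p)[f_i^{-1}] = 0$. Thus $Q/p$ is a finitely generated
$\FF_p[f_1,\ldots,f_h]$-module on which every $f_i$ acts nilpotently, and so it is
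finite. Each $Q_n$ is finitely generated over $\ZZ_{(p)}$, and hence $Q_n = 0$ for all
large $n$.
\end{proof}

\subsection*{Periodic families}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
We may assume $k \ge 8$. Regard $f_2$ and $v$ as elements in the homotopy of the ring
spectrum $A \wedge V \wedge DV$. They commute. Choose positive integers $a$ and $b$ so
that $f_2^a$ and $v^b$ induce multiplication by the same power of $v_2$ on
$K(2)$-homology.

The difference $f_2^a-v^b$ is nilpotent in $K(m)$-homology for every $m$. Indeed,
the ring is $K(m)$-acyclic for $m<2$, the difference vanishes for $m = 2$, and both
terms are nilpotent for $m>2$. So $f_2^a-v^b$ is nilpotent. It is also killed by a
power of $p$. By the binomial theorem, after multiplying $a$ and $b$ by a large
power of $p$ we have $f_2^a = v^b$. It follows that
$$ x_{s+b} = f_2^a\, x_s \quad \text{in } \pi_*A. $$

In each residue class modulo $b$, choose an $s$ such that $x_s$ maps to zero in
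$\pi_*\MString$. By Theorem~\ref{thm:dense} with $h = 2$ and $l = 8$, a power of $f_2$
kills $x_s$ in $\pi_*A$. Hence $x_{s+rb} = 0$ in $\pi_*A$ for all large $r$.
\end{proof}

\subsection*{Assembling the primes}

From here on, spectra are no longer localized.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q_n$ be the cokernel of $\pi_n\MO{k} \to \pi_n\tmf$. The map
$\pi_*\MString \to \pi_*\tmf$ is onto \cite{Dev}. So Theorem~\ref{thm:fp}, with $h = 2$,
$l = 8$, and $R = \tmf_{(p)}$, provides for each prime $p$ an integer $n_p > 0$ such
that
\begin{equation}\label{eq:local}
(Q_n)_{(p)} = 0 \quad \text{for } n \ge n_p.
\end{equation}
In particular, $Q_n$ is torsion for $n \ge n_2$.

There are finitely many monomials $c_4^ic_6^j \in \pi_*\tmf[1/6]$ with degree in the
interval $[n_2,2n_2+12)$. Choose a positive multiple $D$ of $6$ such that all of them
lie in the image of $\pi_*\MO{k}[1/D]$. A monomial of degree at least $2n_2+12$ is the
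product of a monomial with degree in $[n_2,n_2+12)$ and a monomial of degree at least
$n_2$. The image is a subring, so by induction it contains every monomial of degree
at least $n_2$. That is, $Q_n[1/D] = 0$ for $n \ge n_2$.

Together with (\ref{eq:local}), this shows that $Q_n = 0$ for
$n \ge \max_{p \mid D} n_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geometric}]
Part (1) follows from Theorem~\ref{thm:main} for $\MO{k+1}$, by surgery. Part (2)
follows from (1) and (\ref{eq:lattice}). For (3), apply (2) to $c_4^{n/8}$. The
$\hat{A}$-genus is the constant term of the $q$-expansion of the Witten genus, and
$c_4$ has constant term $1$.
\end{proof}

\section{Determination of elements not in the image}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}, beginning with the formula for the Witten
genus that we will use \cite{HBJ}. Let $p \ge 5$, and let $\mathcal{O}$ be the ring of
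Witt vectors of $\overline{\FF}_p$. Given a supersingular elliptic curve over
$\overline{\FF}_p$, lift it to a curve
$$ y^2 = 4x^3-g_2x-g_3, \qquad g_2,g_3 \in \mathcal{O}. $$
Let $\sigma(z)$ and
$$ \wp(z) = z^{-2}+\sum_{w \ge 4} e_wz^{w-2} $$
be its formal Weierstrass functions. Here $e_w = 0$ for odd $w$.

Let $M$ be a closed string manifold, and let $\pm x_i$ be the Chern roots of
$TM \otimes \CC$. The value of the Witten genus of $M$ at this curve, with the
differential $dx/y$, is $\langle \prod_i x_i/\sigma(x_i),[M] \rangle$. Since
$(\log\sigma)'' = -\wp$, this equals
\begin{equation}\label{eq:witten}
\Big\langle \exp\Big(\frac{1}{2}\sum_{w \ge 4} e_w\,(w-2)!\,\ch_w(TM \otimes \CC)\Big),
\,[M] \Big\rangle.
\end{equation}

\begin{lem}\label{lem:ss}
We have $e_w \in \mathcal{O}$ for $w \le p^2-2$.
\end{lem}

\begin{proof}
Let $t = -2x/y$ be the usual coordinate on the formal group of the curve. Then
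$t^2x \in 1+t\mathcal{O}[[t]]$, and $x = \wp(z)$, where $z = z(t)$ is the logarithm. The
formal group law is strictly isomorphic over $\mathcal{O}$ to a $p$-typical one, whose
logarithm is $t+(v_1/p)t^p$ modulo $t^{p^2}$. Supersingularity says that
$v_1 \in p\mathcal{O}$. So $z(t)$ is integral modulo $t^{p^2}$, and its inverse $t(z)$ is
integral modulo $z^{p^2}$. It follows that $z^2\wp(z) = (z/t)^2 \cdot t^2x$ is integral
modulo $z^{p^2-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $H$ be the image of $H^*(M;\ZZ_{(p)})$ in $H^*(M;\QQ)$, and write
$\ch_w = \ch_w(TM \otimes \CC)$. Only the terms with $w \le n/2 \le p^2-2$ contribute to
(\ref{eq:witten}).

Since $M$ is $(4p-1)$-connected, $\ch_w = 0$ for $0<w<2p$. For $w \ge 2p$, the
integrality theorem of Adams \cite[Thm.~1]{Adams} gives
$$ p^{\lfloor (w-2p)/(p-1) \rfloor}\,\ch_w \in H. $$
Let $\alpha$ be the sum of the base $p$ digits of $w-2$. As $w-2<p^2-1$, we have
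$\alpha \le 2p-3$. The $p$-adic valuation of $(w-2)!$ is therefore
$$ \frac{w-2-\alpha}{p-1} > \frac{w-2p}{p-1}, $$
and so $(w-2)!\,\ch_w \in pH$.

By Lemma~\ref{lem:ss}, the argument of the exponential in (\ref{eq:witten}) lies in
$pH \otimes \mathcal{O}$. Since $p^r/r! \in p\ZZ_{(p)}$ for all $r \ge 1$, and since $n>0$,
the number (\ref{eq:witten}) lies in $p\mathcal{O}$. This proves the first assertion.

For the second, let $k$ be large, and let $p$ be the largest prime with $4p \le k$.
Put $n = 2p^2-26$. This is a multiple of $24$, and $n \ge 2k$. Every element of
$\pi_n\MO{k}$ is represented by a $(4p-1)$-connected manifold, so its Witten genus
vanishes at the supersingular curves in characteristic $p$. The form
$24\Delta^{n/24}$ does not vanish at these curves, and it comes from $\pi_n\tmf$ by
(\ref{eq:lattice}). Hence $N(k)>2p^2-26$. By the prime number theorem,
$p = (1/4-o(1))k$.
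\end{proof}

\end{document}
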